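\documentclass[a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sq}{\mathbf{s}}
\newcommand{\wick}[1]{{:}\,#1\,{:}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{Brownian interface limit for invariant measures of the two-dimensional stochastic Allen-Cahn equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the invariant measure of the two-dimensional Allen-Cahn equation with space-time white noise, that is, the $P(\phi)_2$ measure with a symmetric double-well potential. An interface is forced by antiperiodic boundary conditions. The temperature is low but fixed, and the size of the system tends to infinity. Our main result is that there is a single thin interface, that its location is uniformly distributed, and that its shape converges to a Brownian bridge whose variance is the inverse of the surface tension. The proof shows that the kink is a particle: the bottom of the spectrum of the transfer Hamiltonian is an isolated relativistic mass shell. No cluster expansion is used. The main tool is the comparison of different trace formulas for one partition function.
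\end{abstract}

\section{Introduction}

The invariant measure of a bistable reaction-diffusion equation with thermal noise describes a two-phase medium in equilibrium. If the boundary conditions force the phases to coexist, one would like to know the law of the interface between them. In one space dimension the interface is a point, and Weber \cite{We10} showed that it becomes uniformly distributed in the sharp interface limit. In two dimensions the interface is a curve. Capillary wave theory predicts that it is a Brownian path whose variance is the inverse of the surface tension. Here this prediction is proved for the equation with space-time white noise, at a fixed low temperature.

\vskip3ex
\emph{1. Setup and first main result}
\vskip1ex

For a temperature $\eps>0$ and lengths $W,L$ consider
\begin{equation}\label{SACE}
\begin{split}
&\partial_t u=\Delta u-\wick{F'(u)}+\sqrt{2\eps}\,\xi,\\
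&u(x+W,y)=-u(x,y),\qquad u(x,y+L)=u(x,y).
\end{split}
\end{equation}
Here $\xi$ is space-time white noise, and the potential satisfies
\begin{equation}\label{ass}
\begin{cases}
(a)\quad F \text{ is an even polynomial},\\
(b)\quad F\ge0,\text{ and } F(u)=0 \text{ only for } u=\pm1,\\
(c)\quad M^2:=F''(1)>0.
\end{cases}
\end{equation}
The choice $F(u)=\frac12(u^2-1)^2$ gives the $\Phi^4_2$ model. The antiperiodic condition forces an interface without introducing walls.

Let $\nu$ be the centered Gaussian measure with covariance $\eps(-\Delta+M^2)^{-1}$ and the boundary conditions in (\ref{SACE}). The invariant measure of the equation is (see \cite{dPD03})
\begin{equation}\label{mu}
\mu_{W,L}(\mathrm du)=\frac{e^{-V(u)}\,\nu(\mathrm du)}{Z^-_{W,L}},\qquad
V(u)=\frac1\eps\int_0^L\!\!\int_0^W\wick{F(u)-\tfrac12M^2u^2}\ \mathrm dx\,\mathrm dy .
\end{equation}
Wick powers are always formed with the constants of the Gaussian field on the whole plane, so the interaction does not depend on the geometry. We write $Z^+_{W,L}$ for the normalization constant with periodic boundary conditions.

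Since $u$ is a distribution, we average it on a logarithmic scale:
\begin{equation}\label{scales}
h=2\lceil\log^2W\rceil,\qquad R=h^6,\qquad u_R(x,y)=\frac1R\int_x^{x+R}u(r,y)\,\mathrm dr .
\end{equation}
Let $\sq$ be the $2W$-periodic function equal to $1$ on $[0,W)$ and to $-1$ on $[-W,0)$. The position $X(y)\in\RR/2W\ZZ$ of the interface at height $y$ is an explicit function of $u(\cdot,y)$, defined in (\ref{X}). Part (i) below determines it up to an error $O(R)$.

\begin{thm}\label{THM1}
There is $\eps_0>0$ such that for each fixed $\eps\le\eps_0$ there are $\tau>0$, $m\ge\frac12$ and an integer $n\ge1$ with the following properties. Fix $a\in(0,1)$ and let $W\to\infty$ through the integers, with $W^a\le L\le W^{2-a}$.
\begin{enumerate}
\item[(i)] Outside an event whose $\mu_{W,L}$-probability decays faster than any power of $W$, the function $X$ is continuous and
\[
\big|u_R(x,y)-m\,\sq(x-X(y))\big|\le 3/h\qquad\text{whenever }\dist(x,X(y)+W\ZZ)\ge CR .
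\]
\item[(ii)] $X(0)$ is uniformly distributed and independent of $X-X(0)$. The process
\[
\sqrt{\tau/L}\,\big(X(tL)-X(0)\big),\qquad t\in[0,1],
\]
converges in law in $C[0,1]$ to a standard Brownian bridge.
\item[(iii)] The constant $\tau$ is the surface tension. More precisely,
\[
\frac{Z^-_{W,L}}{Z^+_{W,L}}=(1+o(1))\,n\,W\sqrt{\frac{\tau}{2\pi L}}\;e^{-\tau L}.
\]
\end{enumerate}
\end{thm}

In (ii) the increments are lifted continuously to $\RR$, and the process is set to zero if $X$ is not continuous. For $L=W$ the field looks macroscopically like a step function with a uniformly distributed jump, as in \cite{We10}, and (ii) describes the next order. The temperature does not tend to zero. Large fluctuations therefore occur with positive density, and the measure cannot be treated as a perturbation of a Gaussian measure around a minimizer of the energy.

\vskip3ex
\emph{2. Transfer operator heuristic and second main result}
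\vskip1ex

If $y$ is regarded as time, the weight in (\ref{mu}) is the Feynman-Kac weight of an operator which formally reads
\[
H=-\frac\eps2\int_0^W\frac{\delta^2}{\delta\varphi(x)^2}\,\mathrm dx+\frac1\eps\int_0^W\Big[\frac12\varphi'(x)^2+F(\varphi(x))\Big]\mathrm dx .
\]
Its potential is the one-dimensional Ginzburg-Landau energy. On antiperiodic functions the minimizers of this energy form a curve, consisting of the translates of a kink. This suggests that the low-lying states describe a free particle moving along the curve. Euclidean invariance suggests that the mass of the particle equals its rest energy $\tau$. The imaginary time trajectory of such a particle is a Brownian motion with variance $1/\tau$.

Denote by $H_W^+$ and $H_W^-$ the renormalized operators on periodic and on antiperiodic functions (see Section \ref{SEC2}). Let $E(W)$ be the lowest eigenvalue of $H^+_W$. The operator $H_W^-$ commutes with translations, and the momentum $p$ takes values in $\frac\pi W\ZZ$. Put $\omega(p)=\sqrt{\tau^2+p^2}$.

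\begin{thm}\label{THM2}
For $\eps\le\eps_0$ there are $p_0,c,C>0$ such that the following holds for large $W$. For each momentum $|p|\le p_0$, the $n$ lowest eigenvalues of $H_W^--E(W)$ with momentum $p$ equal $\omega(p)+O(e^{-cW})$. All other eigenvalues $\lambda$, of any momentum and counted with multiplicity, satisfy
\[
\sum_\lambda e^{-t(\lambda-\tau)}\le e^{-ct}\qquad\text{for all }t\ge C\log W .
\]
In particular they are at least $\tau+c$.
\end{thm}

The same argument gives the rate of tunnelling between the two phases on a circle.

\begin{thm}\label{THM3}
For $\eps\le\eps_0$ let $\delta(L)$ be the difference of the two lowest eigenvalues of $H_L^+$, and let $K_1$ be the modified Bessel function. Then
\[
\delta(L)=\frac{2n\tau}{\pi}K_1(\tau L)\,\big(1+O(e^{-cL})\big)\qquad\text{as }L\to\infty .
\]
\end{thm}

The integer $n$ counts the species of kinks of minimal mass. One expects that $n=1$ and that $\eps\tau\to\int_{-1}^1\sqrt{2F}$ as $\eps\downarrow0$. Neither statement is proved here, and the Brownian limit does not depend on them.

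\vskip3ex
\emph{3. Motivation and related works}
\vskip1ex

The one-dimensional measure is well understood. The result of \cite{We10} was extended to exponentially long intervals in \cite{OWW14}. The effect of nearby walls was analyzed in \cite{BBB08}, and the Poisson limit of the interfaces was obtained in \cite{BBD24}. In higher dimensions Erbar \cite{Er10} proved concentration around flat interfaces for a discretized equation, in a limit in which the temperature and the mesh vanish together.

For the planar Ising model, Gaussian fluctuations and the Brownian bridge limit go back to Gallavotti \cite{Ga72} and Higuchi \cite{Hi79}. They were extended to all subcritical temperatures in \cite{GI05}. These proofs decompose a lattice contour into weakly dependent pieces. We do not know of a corresponding result for a continuum field.

For $\Phi^4_2$, Glimm, Jaffe and Spencer \cite{GJS76} constructed the low temperature phases and proved their mass gap by an expansion about mean field theory. Soliton sectors in two-dimensional field theories were constructed by Fr\"ohlich \cite{Fr76}, and the soliton mass was related to the surface tension in \cite{BFG78}. The particle structure of solitons was established for lattice models in \cite{FM87}. The semiclassical limit of the continuum kink, with a spatial cutoff, is studied in \cite{St20}. To our knowledge an isolated kink mass shell in the continuum at fixed coupling has not been obtained before. The form $L^{-1/2}e^{-\tau L}$ of the tunnelling rate was predicted in \cite{PF83,BZ85,Mu89}. Rigorous lattice results on this rate are in \cite{BI92}.

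Our basic tool is Nelson's symmetry, which says that any direction of the plane can serve as time (see \cite{Si74}). Its use for finite size effects is familiar from \cite{Lu86}. We first apply it to get a finite size criterion for a spectral gap. Such criteria go back to \cite{DS85}, and ratios of torus partition functions are a known test for ground state degeneracy \cite{GW09}. No priority is claimed for this step. We then apply the symmetry to sheared tori. This expresses the trace of $e^{-LH_W^-}$ at fixed momentum through $\delta(\cdot)$ alone, independently of $W$. Because eigenvalues have integer multiplicities, this forces the existence of a particle. Rotation invariance then fixes its dispersion relation.

\vskip3ex
\emph{4. Structure of the paper}
\vskip1ex

Section \ref{SEC2} contains the trace formula and the limit $\eps\downarrow0$ on a fixed torus. The spectral gap is proved in Section \ref{SEC3}, and Theorems \ref{THM2} and \ref{THM3} in Section \ref{SEC4}. The proof of Theorem \ref{THM1} is completed in Section \ref{SEC5}. Positive constants $c,C$ may change from line to line. Unless stated otherwise they may depend on $F$, $\eps$ and $a$, but never on the size of the torus.

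\section{The partition function}\label{SEC2}

In this section we define the partition function of an arbitrary flat torus and recall its representation as a trace. We then compute its limit as $\eps\downarrow0$ on a fixed torus. This is the only place where the smallness of $\eps$ is used.

Let $\Gamma\subset\RR^2$ be a lattice of covolume $|\Gamma|$ and let $\chi\colon\Gamma\to\{\pm1\}$ be a character. Define $\nu$, $V$ and the Gibbs measure as in (\ref{mu}), for fields with $u(\cdot+\gamma)=\chi(\gamma)u$. Put
\begin{equation}\label{Z}
Z(\Gamma,\chi)=Z_0(\Gamma,\chi)\int e^{-V}\mathrm d\nu,\qquad
\log Z_0(\Gamma,\chi)=|\Gamma|\sum_{\gamma\in\Gamma\setminus0}\chi(\gamma)\int_0^\infty e^{-M^2t-|\gamma|^2/4t}\frac{\mathrm dt}{8\pi t^2}.
\end{equation}
The factor $Z_0$ is the Gaussian determinant with its bulk term removed, and it does not depend on $\eps$. Both factors are invariant under isometries of the plane. For the $W\times L$ rectangle with signs $\alpha$ in the $x$-direction and $\beta$ in the $y$-direction we write $Z_{\alpha\beta}(W,L)$. Thus
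\begin{equation}\label{sym}
Z_{\alpha\beta}(W,L)=Z_{\beta\alpha}(L,W)>0 .
\end{equation}

Consider the $L^2$ space of the Gaussian measure with covariance $\frac\eps2(-\partial_x^2+M^2)^{-1/2}$ on fields with $\varphi(\cdot+W)=\alpha\varphi$. Let $U_s$ be the translation by $s$ and $\Theta$ the flip $\varphi\mapsto-\varphi$. We use the following standard facts about $P(\phi)_2$ on a circle.

\begin{lemma}\label{trace}
There is a self-adjoint operator $H_W^\alpha$, bounded below and commuting with $U_s$ and $\Theta$, such that $e^{-tH_W^\alpha}$ is trace class and positivity improving for $t>0$. Suppose that $\Gamma$ is generated by $(W,0)$ and $(s,t)$, and that $\chi(W,0)=\alpha$. Then
\begin{equation}\label{FKN}
Z(\Gamma,\chi)=\begin{cases}\Tr\big(U_s\,e^{-tH_W^\alpha}\big)&\text{if }\chi(s,t)=1,\\ \Tr\big(U_s\Theta\,e^{-tH_W^\alpha}\big)&\text{if }\chi(s,t)=-1.\end{cases}
\end{equation}
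\end{lemma}

For $s=0$ and trivial $\chi$ this is the periodic Feynman-Kac-Nelson formula \cite{HK74,Si74,GJ87}, and the proof is the same in general. With finitely many Fourier modes in $x$, the Hamiltonian is a finite dimensional Schr\"odinger operator. The maps $U_s$ and $\Theta$ are orthogonal maps of its configuration space, and they prescribe how the Gaussian loop closes up. The cutoff is removed by Nelson's estimate. The free trace is $\prod_k(1-\chi(s,t)e^{iks-t\sqrt{k^2+M^2}})^{-1}$. By Poisson summation it accounts for the terms in (\ref{Z}) with $\gamma$ off the $x$-axis. The other terms are proportional to $t$ and are included in $H_W^\alpha$ as a constant.

By the Perron-Frobenius theorem the ground state of $H_W^\alpha$ is simple and positive. Hence it is even and translation invariant.

Let $A$ be a function of the field in a slab of thickness $t$ in the time direction. We write $[A]$ for the operator whose kernel is that of $e^{-tH}$, multiplied by the conditional expectation of $A$ given the two boundary values. Expectations of products of observables in disjoint slabs are computed by inserting these operators in (\ref{FKN}) and dividing by $Z$. Since the kernels are pointwise comparable, $|A|\le B$ implies $\|[A]\|\le\|[B]\|$. If $A^*$ is the mirror image of $A$ in the adjacent slab, then the Hilbert-Schmidt norm satisfies
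\begin{equation}\label{HS}
\|[A]\|_{\mathrm{HS}}^2=Z_{\alpha+}(W,2t)\,\EE[AA^*],
\end{equation}
where the expectation refers to the $W\times2t$ torus.

\begin{lemma}\label{crude}
For a periodic circle of length $L\ge1$ and a slab of thickness one, $\|[A]\|\le e^{CL}\|A\|_{L^4(\nu)}$. Here $\nu$ is the Gaussian measure on the periodic $L\times2$ torus.
\end{lemma}
\begin{proof}
By (\ref{HS}) and H\"older's inequality, $\|[A]\|^2\le Z_0\|e^{-V}\|_{L^2(\nu)}\|A\|^2_{L^4(\nu)}$. We have $|\log Z_0|\le CL$. Now apply Lemma \ref{trace} to the interaction $2V$, with the circle of length $2$ as space. This gives $Z_0\int e^{-2V}\mathrm d\nu=\Tr e^{-L\tilde H}\le(\Tr e^{-\tilde H})^L$ for a fixed operator $\tilde H$.
\end{proof}

For later use put
\[
\bar u(x,y)=\int_0^1u(x+r,y)\,\mathrm dr,\qquad g_K(v)=\max(-K,\min(K,v)).
\]
Laplace asymptotics of the following kind are known; see \cite{GST24} for a full expansion in the quartic case. We include the short proof of what we need.

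\begin{prop}\label{Laplace}
Fix a rectangular torus and let $\eps\downarrow0$. Then $Z(\Gamma,\chi)\to0$ if $\chi$ is nontrivial, and $Z(\Gamma,1)\to2Z_0(\Gamma,1)$. In the periodic case $\EE[g_1(\bar u(z))g_1(\bar u(z'))]\to1$ for all $z,z'$.
\end{prop}
\begin{proof}
Let $2d$ be the degree of $F$. Under $\nu$ the vector $Y=(\int\wick{u^k})_{k\le2d}$ satisfies the large deviation principle for Wiener chaos \cite[Section 3]{HW15}. Its speed is $1/\eps$ and its good rate function is
\[
I(\eta)=\inf\Big\{\tfrac12\int|\nabla v|^2+M^2v^2\ :\ \int v^k=\eta_k\text{ for all }k\le 2d\Big\}.
\]
The variable $\eps V$ is an affine function of $Y$.

Let $V_r$ be the interaction for the field mollified at scale $r$, and let $\eps\le1$. Then $\eps V_r\ge-C(1+|\log r|)^d$. By hypercontractivity, $\|\eps(V-V_r)\|_{L^q}\le Cr^{c}(1+\eps q)^d$. The constants here do not depend on $\eps$. Chebyshev's inequality with $q=r^{-c/2d}/\eps$ gives
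\[
\nu(\eps V\le-t)\le\exp\big(-e^{ct^{1/d}}/\eps\big)\qquad\text{for }t\ge C .
\]
So Varadhan's upper bound applies. For a closed set $\mathcal C$, the integral of $e^{-V}$ over $\{Y\in\mathcal C\}$ is exponentially small, provided that $\int\frac12|\nabla v|^2+F(v)$ is bounded away from zero on the functions with moments in $\mathcal C$. By (\ref{ass}) and compactness this covers the whole space if $\chi$ is nontrivial. In the periodic case it covers the complement of the two sets
\[
\mathcal O_\pm=\Big\{\Big|\int\wick{(u\mp1)^k}\Big|<\kappa^k\text{ for all }k\le2d\Big\},
\]
which are disjoint for small $\kappa>0$.

On $\mathcal O_+$ write $u=1+\sqrt\eps\,\psi$ and $X_k=\int\wick{\psi^k}$. The Cameron-Martin formula gives
\[
\int_{\mathcal O_+}e^{-V}\mathrm d\nu=\EE\Big[\exp\Big(-\sum_{k\ge3}\frac{F^{(k)}(1)}{k!}\eps^{k/2-1}X_k\Big);\ \eps^{k/2}|X_k|<\kappa^k\text{ for all }k\Big],
\]
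where $\psi$ is centered Gaussian with covariance $(-\Delta+M^2)^{-1}$. On this event the exponent is at most $C\kappa\sum_{k\ge3}|X_k|^{2/k}$. For small $\kappa$ the exponential of this bound is integrable, again by hypercontractivity. By dominated convergence the integral tends to $1$, also with the factor $g_1(\bar u(z))g_1(\bar u(z'))$ inserted. The set $\mathcal O_-$ is symmetric.
\end{proof}

\section{Spectral estimates}\label{SEC3}

In this section we show that $H_L^+$ has two nearly degenerate ground states, and that the rest of its spectrum is separated from them uniformly in $L$. To remove the degeneracy we sum over the boundary conditions. Define
\[
\hat Z(W,L)=\frac12\sum_{\alpha,\beta}Z_{\alpha\beta}(W,L),\qquad S(W,L)=\log\frac{\hat Z(W,L)^2}{\hat Z(W,2L)} .
\]
By (\ref{sym}) the function $\hat Z$ is symmetric. By (\ref{FKN}) we have $\hat Z(W,L)=\Tr e^{-L\hat H_W}$, where $\hat H_W$ is the direct sum of the even parts of $H_W^+$ and $H_W^-$. Hence $S\ge0$, and by log-convexity $S(W,L)$ is nonincreasing in $L$.

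By Proposition \ref{Laplace}, $\hat Z\to Z_0(\Gamma,1)$ as $\eps\downarrow0$. By (\ref{Z}) this limit is close to $1$ on large rectangles of bounded aspect ratio. We can therefore fix $L_0$, and then $\eps_0$, such that
\begin{equation}\label{crit}
S(2L_0,L_0)\le\tfrac1{100}\qquad\text{for all }\eps\le\eps_0 .
\end{equation}

\begin{prop}\label{gap}
Assume (\ref{crit}). There are $c,L_1>0$, depending only on $L_0$, and $e_\infty\in\RR$ such that the following holds for $L\ge L_1$ and $t\ge L/2$.
\begin{enumerate}
\item[(i)] The two lowest eigenvalues $E(L)<E(L)+\delta(L)$ of $H_L^+$ are simple. Their eigenvectors $\Omega_e$ and $\Omega_o$ are even and odd respectively, and both are translation invariant. Moreover $\delta(L)\le e^{-cL}$ and $|E(L)-e_\infty L|\le e^{-cL}$.
\item[(ii)] The trace of $e^{-t(H_L^+-E(L))}$ on $\{\Omega_e,\Omega_o\}^\perp$ is at most $e^{-ct}$. So is the full trace of $e^{-t(H_L^--E(L))}$.
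\end{enumerate}
\end{prop}
\begin{proof}
All constants in this proof depend only on $L_0$. Since $Z_{-+}(W,t)=Z_{+-}(t,W)\le Z_{++}(W,t)$, the lowest eigenvalue of $\hat H_W$ is $E(W)$. Put $\rho(W,t)=e^{tE(W)}\hat Z(W,t)-1$. This is a sum of $t$-th powers of numbers in $[0,1]$. Therefore
\begin{equation}\label{rho}
\rho(W,t')\le\rho(W,t)^{t'/t}\quad\text{for }t'\ge t,\qquad \log(1+\rho)\le S\le2\rho .
\end{equation}

\emph{Doubling.} The symmetry of $\hat Z$ gives the identity
\[
S(2W,L)=2S(W,L)-2S(L,W)+S(2L,W).
\]
Let $\sigma(L)=S(2L,L)$. Taking $W=2L$ yields $S(4L,L)\le2\sigma(L)+S(2L,2L)\le3\sigma(L)$. By (\ref{rho}), if $\sigma(L)\le\frac1{100}$ then
\[
\sigma(2L)\le2\rho(4L,L)^2\le2\big(e^{3\sigma(L)}-1\big)^2\le20\,\sigma(L)^2 .
\]
Hence $20\,\sigma(2^jL_0)\le5^{-2^j}$. It follows that $\rho(W,t)\le e^{-ct}$ for $W=2^jL_0$, $j\ge1$, and $t\ge W/2$.

\emph{General lengths.} For such $W$ and $L\in[2W,4W]$ we get
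\[
S(L,W)=2\log\hat Z(W,L)-\log\hat Z(2W,L)=L\big(E(2W)-2E(W)\big)+O(e^{-cW}).
\]
At $L=2W$ the left side is $\sigma(W)=O(e^{-cW})$. So it is $O(e^{-cW})$ on the whole interval. Since $S(L,L/2)\le S(L,W)$, (\ref{rho}) gives
\begin{equation}\label{rho2}
\rho(L,t)\le e^{-ct}\qquad\text{for all large $L$ and all }t\ge L/2 .
\end{equation}
For $t\in[L,2L]$ we can now compare $\hat Z(L,t)=e^{-tE(L)}(1+O(e^{-cL}))$ with $\hat Z(t,L)=e^{-LE(t)}(1+O(e^{-cL}))$. This shows that $E(L)/L$ converges exponentially fast to a limit $e_\infty$.

\emph{The odd parts.} The bound (\ref{rho2}) controls the even parts of $H_L^\pm$. Since $Z_{--}>0$, the full trace of $e^{-tH_L^-}$ is at most twice its even part. This gives the second claim in (ii).

The difference between the even and the odd trace of $e^{-tH_L^+}$ is $Z_{+-}(L,t)$. For $t\in\{L/2,L\}$ the claim just proved gives
\[
Z_{+-}(L,t)=\Tr e^{-LH_t^-}\le Ce^{-cL}\hat Z(t,L)\le Ce^{-cL}e^{-tE(L)} .
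\]
Thus the odd eigenvalues $\lambda_1\ge\lambda_2\ge\dots$ of $e^{-\frac L2(H_L^+-E(L))}$ satisfy
\[
\sum\lambda_i=1+O(e^{-cL}),\qquad \sum\lambda_i^2=1+O(e^{-cL}).
\]
Hence $\lambda_1\ge\sum\lambda_i^2/\sum\lambda_i\ge1-Ce^{-cL}$ and $\sum_{i\ge2}\lambda_i\le Ce^{-cL}$. This proves the bound on $\delta(L)$. It also proves (ii) for $t=L/2$, and larger $t$ follow as in (\ref{rho}). Finally, the translations form a connected group acting on the real line spanned by $\Omega_o$, so they fix $\Omega_o$.
\end{proof}

From now on we multiply $Z(\Gamma,\chi)$ by $e^{e_\infty|\Gamma|}$ and subtract $e_\infty L$ from $H^\pm_L$. This changes no measure and no energy difference, and it gives $|E(L)|\le e^{-cL}$.

We can evaluate any partition function by using a primitive lattice vector $v$ as the spatial circle. Let $\chi$ be nontrivial, $\ell=|v|\ge L_1$ and $t=|\Gamma|/\ell\ge\ell/2$. Rotation invariance, (\ref{FKN}) and Proposition \ref{gap} give
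\begin{equation}\label{chan}
Z(\Gamma,\chi)=e^{-tE(\ell)}\times\begin{cases}1-e^{-t\delta(\ell)}+O(e^{-ct})&\text{if }\chi(v)=1,\\ O(e^{-ct})&\text{if }\chi(v)=-1.\end{cases}
\end{equation}

\section{Concentration of the spectrum around the mass shell}\label{SEC4}

In this section we prove Theorems \ref{THM2} and \ref{THM3}. Lemma \ref{apriori} gives a lower bound on $\delta$, which is needed to make the errors in (\ref{chan}) negligible. Proposition \ref{shear} computes the trace at fixed momentum in terms of $\delta$. Proposition \ref{atom} extracts the particle from this formula.

\begin{lemma}\label{apriori}
For large $L$ and all $\ell\ge L$,
\[
\delta(L)\ge e^{-CL},\qquad \delta(L+1)\ge\delta(L)/C,\qquad \delta(\ell)\le(1+Ce^{-cL})\,e^{-c(\ell-L)}\delta(L).
\]
\end{lemma}
\begin{proof}
The function $\ell\mapsto Z_{-+}(W,\ell)=\Tr e^{-\ell H_W^-}$ is log-convex. By (\ref{chan}), for $W\ge\ell/2$,
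\begin{equation}\label{rect}
Z_{-+}(W,\ell)=e^{-WE(\ell)}\big(1-e^{-W\delta(\ell)}+O(e^{-cW})\big).
\end{equation}

We first prove a rough bound on $D=-\log\delta$. We know that $D(L)\ge cL$. Let $L'\in[L,3L/2]$, put $D^*=\max(D(L),D(L'))$ and take $W=2D^*/c$. Then the error in (\ref{rect}) is negligible for $\ell=L$ and for $\ell=L'$. We use
\[
Z_{-+}(W,L)^2\le Z_{-+}(W,L')\,Z_{-+}(W,2L-L').
\]
The bracket in (\ref{rect}) is at least $\delta(L)/4$ on the left. On the right the two brackets are at most $2W\delta(L')$ and $2$. Thus for large $L$
\[
D(L')\le2D(L)+\log(64W)+4We^{-cL/2}\le2D(L)+D^*/4 .
\]
So $D(L')\le3D(L)$. We start from one large length, at which $D$ is finite because the ground state is simple. Iteration gives $D(L)\le CL^3$.

Now take $W=L^4$. Then (\ref{rect}) becomes $Z_{-+}(W,\ell)=W\delta(\ell)(1+O(e^{-cL}))$ for $\ell\in[L,3L]$. Since $H_W^-\ge c$, the third claim follows for these $\ell$, and then for all $\ell\ge L$ by iteration. Log-convexity gives
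\[
D(L'+1)-D(L')\le D(L+1)-D(L)+Ce^{-cL}\qquad\text{for }L'\in[L,2L].
\]
The errors are summable over dyadic scales, so $D(L+1)-D(L)$ is bounded above. This proves the first two claims.
\end{proof}

The function $\delta$ is measurable. Indeed $-\delta(\ell)$ is the limit of $t^{-1}\log(1-Z_{+-}(\ell,t)/Z_{++}(\ell,t))$ as $t\to\infty$, and these functions are continuous in $\ell$ by (\ref{sym}).

Let $\Tr_p$ be the trace over the states of momentum $p$. For a large constant $C_0$ put
\[
I_W=[C_0\log W,\ W/C_0].
\]

\begin{prop}\label{shear}
For large $W$, $L\in I_W$ and all $p\in\frac\pi W\ZZ$,
\begin{equation}\label{tp}
\Tr_p e^{-LH_W^-}=\frac12\int_\RR\frac L\ell\,\delta(\ell)\,e^{-ips}\,\mathrm ds+O\big(e^{-cL}\delta(L)\big),\qquad \ell=\sqrt{L^2+s^2}.
\end{equation}
Moreover $\Tr e^{-LH_W^-}=W\delta(L)(1+O(e^{-cL}))$.
\end{prop}
\begin{proof}
Let $\Gamma$ be generated by $(W,0)$ and $(s,L)$, with $\chi(W,0)=-1$ and $\chi(s,L)=1$. Write $Z(s)=Z(\Gamma,\chi)=\Tr(U_se^{-LH_W^-})$. Then
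\[
\Tr_pe^{-LH_W^-}=\frac1{2W}\int_{-W}^We^{-ips}Z(s)\,\mathrm ds .
\]
We use twice that, for large $C_0$, powers of $W$ can be absorbed in $e^{-cL}$, and that $e^{-c\sqrt{WL}}\le e^{-L}\delta(L)$ by Lemma \ref{apriori}.

If $|s|\le2L$, apply (\ref{chan}) with $v=(s,L)$. Then $t=WL/\ell\in[W/3,W]$, and
\[
Z(s)=W\frac L\ell\,\delta(\ell)+O\big(e^{-cL}\delta(L)\big).
\]
The case $s=0$ is the last assertion of the proposition.

If $2L<|s|\le W$, let $v$ be a shortest nonzero vector of $\Gamma$. Then $L\le|v|$ and $|v|^2\le\frac2{\sqrt3}WL$. So $t=WL/|v|$ satisfies $\frac12\max(|v|,\sqrt{WL})\le t\le W$, and (\ref{chan}) applies. If $\chi(v)=-1$, it gives $Z(s)\le Ce^{-ct}$. If $\chi(v)=1$, then $v=k(W,0)+j(s,L)$ with $k$ even. Considering $j=0$, $|j|=1$ and $|j|\ge2$ in turn shows that $|v|\ge2L$. In this case
\[
Z(s)\le CW\delta(|v|)+Ce^{-ct},\qquad \delta(|v|)\le Ce^{-cL}\delta(L).
\]
In both cases $Z(s)=O(e^{-cL}\delta(L))$. By Lemma \ref{apriori} the same bound holds for the part $|s|>2L$ of the integral in (\ref{tp}).
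\end{proof}

Let $f(L)$ be the main term in (\ref{tp}) for $p=0$. The range $|s|\le1$ and Lemma \ref{apriori} give $f(L)\ge\delta(L)/C$. Therefore
\begin{equation}\label{f}
\Tr_0e^{-LH_W^-}=f(L)\big(1+O(e^{-cL})\big)\qquad\text{for }L\in I_W .
\end{equation}
The function $f$ does not depend on $W$, and the left side is a sum of exponentials with integer coefficients. We show that these two facts determine the asymptotics of $f$.

\begin{prop}\label{atom}
There are $\tau>0$ and an integer $n\ge1$ such that $f(L)=ne^{-\tau L}(1+O(e^{-cL}))$.
\end{prop}
\begin{proof}
Given a large $L$, take $W=L^2$. Let $E_1\le E_2\le\dots$ be the eigenvalues of $H_W^-$ with momentum zero. Put
\[
N(t)=\frac{f(t)^2}{f(2t)},\qquad N_W(t)=\frac{(\sum e^{-tE_i})^2}{\sum e^{-2tE_i}} .
\]
By (\ref{f}), $N(t)=N_W(t)(1+O(e^{-cL}))$ for $t\in[L,2L]$. The function $N_W$ is at least $1$, and it is nonincreasing by log-convexity. Hence $N(t)\le(1+Ce^{-cL})N(L)$ for $t\in[L,2L]$, and by iteration for all $t\ge L$. So $N$ has a limit $n\in[1,\infty)$, and
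\begin{equation}\label{Nlow}
N(L)\ge n-Ce^{-cL}.
\end{equation}

\emph{The limit is an integer.} Let $w_i=e^{-LE_i}/\sum_je^{-LE_j}$. As $L\to\infty$ we have
\[
\sum w_i^2\to n^{-1},\qquad \sum w_i^4=\frac1{N_W(L)^2N_W(2L)}\to n^{-3}.
\]
By the Cauchy-Schwarz inequality $\limsup\sum w_i^3\le n^{-2}$. Hence $\sum w_i(w_i-1/n)^2\to0$. Since $\sum w_i=1$, the number $n$ is an integer, the first $n$ weights tend to $1/n$, and the sum of the others tends to zero.

\emph{The rate.} Put $x_i=w_i/w_1\le1$ and
\[
r=\sum_{i>n}x_i,\qquad s_k=\sum_{i\le n}x_i^k,\qquad v=ns_2-s_1^2=\sum_{i<j\le n}(x_i-x_j)^2 .
\]
We have $r\to0$ and $x_i\to1$ for $i\le n$. In particular $ns_4-s_2^2=\sum_{i<j\le n}(x_i^2-x_j^2)^2\ge v$. Using also $\sum_{i>n}x_i^2\le r^2$ and $1\le s_4\le s_2\le s_1\le n$, we get
\[
N_W(2L)\le\frac{(s_2+r^2)^2}{s_4}\le n-\frac vn+Cr^2,\qquad
N_W(L)\ge\frac{(s_1+r)^2}{s_2+r^2}\ge n-v+2r-Cr^2 .
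\]
Write $\eta(L)=|N(L)-n|$. The first inequality and (\ref{Nlow}) bound both $v$ and $\eta(2L)$ by $C(r^2+e^{-cL})$. The second one then gives $r\le C(\eta(L)+e^{-cL})$. Altogether
\[
\eta(2L)\le C\eta(L)^2+Ce^{-cL},\qquad\eta(L)\to0 .
\]
For a large $L_*$ we have $2C\eta(L)\le e^{-L/L_*}$ on $[L_*,2L_*]$, and the recursion extends this bound to all $L\ge L_*$. Thus $r$ and $v$ are exponentially small. By (\ref{f}),
\[
f(t)=ne^{-tE_1}\big(1+O(e^{-cL})\big)\qquad\text{for }t\in[L,4L].
\]
Comparing overlapping intervals shows that $E_1$ converges exponentially fast as $L\to\infty$. Its limit $\tau$ is positive because $H_W^-\ge c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{THM3}]
Insert the definition of $f$ and pass to polar coordinates. With $\ell=\sqrt{L^2+s^2}$ this gives
\[
\int_\RR\frac{f(\ell)}\ell\,\mathrm ds=\pi\int_L^\infty\delta(t)\,\mathrm dt .
\]
By Proposition \ref{atom} the left side is $2nK_0(\tau L)(1+O(e^{-cL}))$. By Lemma \ref{apriori}, up to factors $1+O(e^{-cL})$, the value $\delta(L)$ lies between the averages of $\delta$ over $[L,L+\eta]$ and over $[L-\eta,L]$. Take $\eta=e^{-cL/2}$ and use $K_0'=-K_1$.
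\end{proof}

\begin{proof}[Proof of Theorem \ref{THM2}]
The Fourier transform of $s\mapsto\frac{\tau L}{\pi\ell}K_1(\tau\ell)$ is $e^{-L\omega(p)}$. So (\ref{tp}) and Theorem \ref{THM3} give, for some $c_1>0$ and uniformly in $p$ and $L\in I_W$,
\begin{equation}\label{shell}
\Tr_pe^{-LH_W^-}=ne^{-L\omega(p)}+O\big(e^{-(\tau+c_1)L}\big).
\end{equation}
Choose $p_0$ with $\omega(p_0)=\tau+c_1/6$. Let $|p|\le p_0$ and $L=W/(3C_0)$, and put $x_i=e^{-L(E_i-\omega(p))}$, where $E_i$ are now the eigenvalues with momentum $p$. Applying (\ref{shell}) at $L$, $2L$ and $3L$ gives
\[
\sum x_i^k=n+O(e^{-c_1L/2}),\qquad k=1,2,3 .
\]
Hence $\sum x_i(x_i-1)^2=O(e^{-c_1L/2})$. So exactly $n$ of the $x_i$ equal $1+O(e^{-cW})$, and the others are exponentially small. This is the first assertion.

By the last statement of Proposition \ref{shear}, Theorem \ref{THM3} and Poisson summation,
\[
\Tr e^{-LH_W^-}=n\sum_{p\in\frac\pi W\ZZ}e^{-L\omega(p)}+O\big(We^{-(\tau+c)L}\big)\qquad\text{for }L\in I_W .
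\]
Take $L=C_1\log W$ with $C_1\ge C_0$, and subtract the eigenvalues just found. The remaining ones satisfy $\sum e^{-L(\lambda-\tau)}\le CWe^{-cL}$, with $c$ independent of $C_1$. This is at most $e^{-cL/2}$ if $C_1$ is large. Larger times follow as in (\ref{rho}).
\end{proof}

\section{Conclusion}\label{SEC5}

In this section we prove Theorem \ref{THM1}. We first identify the magnetization. Then we use $x$ as time to show that there is a single thin interface on a torus of height $h$. Finally we use $y$ as time to transfer this to the torus of height $L$, where Theorem \ref{THM2} gives the law of $X$.

Take $x$ as time and a periodic circle of length $L$ as space. We normalize $T=e^{-(H_L^+-E(L))}$, and the operators $[A]$ accordingly. The observable $g_K(\bar u(0,0))$ belongs to a unit slab. It is odd, and it is invariant under the reflection of the slab. Put
\[
m_L(K)=\big|\langle\Omega_o,[g_K(\bar u(0,0))]\,\Omega_e\rangle\big| .
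\]
Let $\Lambda$ be the $C^{1/3}$ norm of $(x,y)\mapsto\int_0^xu(r,y)\,\mathrm dr$ on the unit square. Under the Gaussian measure of Lemma \ref{crude}, the increments of this function have variance at most $C(|x-x'|+|y-y'|)$. So $\Lambda$ has Gaussian tails, uniformly in $L$. Lemma \ref{crude} gives
\begin{equation}\label{tail}
\big\|[(1+\Lambda)\mathbf 1_{\Lambda>L}]\big\|\le e^{-cL^2}\qquad\text{for large }L .
\end{equation}

\begin{lemma}\label{mag}
If $\eps_0$ is small enough, there is $m\ge\frac12$ such that $m_L(L)=m+O(e^{-cL})$.
\end{lemma}
\begin{proof}
On the periodic $W\times L$ torus with $\frac23\le W/L\le\frac32$, consider
\[
\mathcal C_K(W,L)=\EE\big[g_K(\bar u(0,0))\,g_K(\bar u(W/2,L/2))\big].
\]
With $x$ as time, Proposition \ref{gap} gives $\mathcal C_K(W,L)=m_L(K)^2+O(K^2e^{-cL})$. With $y$ as time it shows that, up to the same error, $\mathcal C_K(W,L)$ depends only on $W$ and $K$. Therefore
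\[
|m_L(K)^2-m_{L'}(K)^2|\le CK^2e^{-cL}\qquad\text{for }L'\in[L,3L/2],
\]
with constants depending only on $L_0$. By (\ref{tail}), replacing $K=L$ by $K=L'$ causes a negligible error. So $m_L(L)^2$ converges exponentially fast to a limit $m^2$.

For $K=1$ the same estimate gives $\lim_Lm_L(1)^2\ge\mathcal C_1(L_2,L_2)-Ce^{-cL_2}$. Fix a large $L_2$, independent of $\eps$. By Proposition \ref{Laplace} the right side is at least $\frac12$ for small $\eps$. Finally, the functions $g_K\pm g_1$ are odd and nondecreasing for $K\ge1$. The FKG inequality for $P(\phi)_2$ \cite{GRS75,GRS76} therefore gives $\mathcal C_K(L,L)\ge\mathcal C_1(L,L)$. Hence $m^2\ge\frac12$.
\end{proof}

Recall $h$ and $R$ from (\ref{scales}). We call $u$ \emph{flat} on an interval $I$ of heights if there is $X_0\in\RR/2W\ZZ$ such that
\begin{equation}\label{flat}
|u_R(x,y)-m\,\sq(x-X_0)|\le3/h\qquad\text{for }y\in I\text{ and }\dist(x,X_0+W\ZZ)\ge3R .
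\end{equation}

\begin{prop}\label{short}
Under $\mu_{W,h}$ the field is flat on $[0,h]$ with probability at least $1-e^{-ch}$.
\end{prop}
\begin{proof}
We use $x$ as time on the circle of length $h$, and write $\delta=\delta(h)\in[e^{-Ch},e^{-ch}]$. By Proposition \ref{gap}, $\Tr(\Theta T^W)\ge W\delta/2$. So an event $A$ in a slab of thickness $k\le R$ has probability
\begin{equation}\label{prob}
\frac{\Tr(\Theta[\mathbf 1_A]T^{W-k})}{\Tr(\Theta T^W)}\le e^{Ch}\,\|[\mathbf 1_A]\| .
\end{equation}

\emph{Phase labels.} Choose the sign of $\Omega_o$ so that the matrix element defining $m_h(h)$ is positive. Let $\zeta=\Omega_o/\Omega_e$, and let $\vartheta=\pm1$ be its sign, defined on $\{\zeta=0\}$ by any odd rule. Let $\zeta_0,\zeta_1$ be consecutive values of $\zeta$ along the stationary Markov chain with kernel $\Omega_e^{-1}T\Omega_e$. Then
\[
\EE\zeta_0^2=1,\qquad \EE(|\zeta_0|-|\zeta_1|)^2\le\EE(\zeta_0-\zeta_1)^2\le2\delta .
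\]
Since $|\zeta|$ is even, the spectral gap in the even sector gives $\operatorname{Var}|\zeta|\le C\delta$. Hence
\begin{equation}\label{label}
\|\Omega_o-\vartheta\,\Omega_e\|^2=\EE(|\zeta_0|-1)^2\le C\delta .
\end{equation}
We assign to $j\in\ZZ$ the label $\vartheta(u(j,\cdot))$. A change of label between $j$ and $j+1$ is called a flip.

\emph{All flips are close together.} Let $J$ be the operator of a flip. On a flip $|\zeta_i|\le|\zeta_0-\zeta_1|$ for $i=0,1$, so that $1+|\zeta_i|\le2|\zeta_0-\zeta_1|+||\zeta_i|-1|$. The matrix elements of $J$ between $\Omega_e$ and $\Omega_o$, including the diagonal ones, are thus bounded by
\[
\EE\big[(1+|\zeta_0|)(1+|\zeta_1|);\ \text{flip}\big]\le C\delta .
\]
By Proposition \ref{gap} it follows that $|\Tr(\Theta JT^kJT^{k'})|\le C(\delta^2+e^{-cR})$ for $k,k'\ge R-1$. The probability of two flips at distance at least $R$ modulo $W$ is therefore at most
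\[
CW^2\,\frac{\delta^2+e^{-cR}}{W\delta}\le e^{-ch}.
\]
Off this event, antiperiodicity shows that there is $X_0$ such that $j$ has the label $\sq(j-X_0)$ whenever $\dist(j,X_0+W\ZZ)\ge R+1$.

\emph{Concentration between flips.} Consider the space of vectors supported in $\{\vartheta=1\}$. By (\ref{label}) its unit vector $v=\sqrt2\,\mathbf 1_{\vartheta=1}\Omega_e$ equals $(\Omega_e+\Omega_o)/\sqrt2+O(\sqrt\delta)$. A unit vector of this space that is orthogonal to $v$ is orthogonal to $\Omega_e$, and its overlap with $\Omega_o$ is $O(\sqrt\delta)$. So $Tv=v+O(\sqrt\delta)$, and $T$ has norm at most $1-c$ on the complement of $v$ in this space.

Let $\sigma=g_h(\bar u(0,0))-m$. Then $|\sigma|\le2h$, and $\langle v,[\sigma]v\rangle=O(e^{-ch})$ by Lemma \ref{mag}. For $|\lambda|h\le1$ we have $[e^{\lambda\sigma}]=T+\lambda[\sigma]+O(\lambda^2h^2)$. Take unit vectors $\psi,\psi'$ in the space above, and let $b,b'$ be the norms of their components orthogonal to $v$. Then
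\begin{align*}
|\langle\psi',[e^{\lambda\sigma}]\psi\rangle|&\le1-c(b^2+b'^2)+C|\lambda|h(b+b')+C\lambda^2h^2+Ce^{-ch}\\
&\le1+C\lambda^2h^2+Ce^{-ch}.
\end{align*}
Consider the event that $0,\dots,R$ all have the label $1$ and that
\[
\Big|\frac1R\sum_{j=0}^{R-1}g_h(\bar u(j,0))-m\Big|>\frac1h .
\]
By the exponential Chebyshev inequality with $\lambda=\pm c/h^3$, its operator has norm at most $Ce^{-cR/h^4}=Ce^{-ch^2}$. By (\ref{prob}) its probability is at most $e^{-ch^2}$. The same holds for the label $-1$, with $-m$ in place of $m$.

We take a union bound over the translates of these events by integer $x$, and by $y$ in a grid of mesh $h^{-6}$. By (\ref{tail}) and (\ref{prob}) we may also assume that all integer translates of $\Lambda$ are at most $h$. Then $g_h(\bar u)=\bar u$ at all points concerned. Passing from the grid to an arbitrary point $(x,y)$ changes $u_R$ by at most $1/h+2h/R$. This proves (\ref{flat}).
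\end{proof}

We now define the position of the interface by
\begin{equation}\label{X}
X(y)=\operatorname*{argmax}_{X\in\RR/2W\ZZ}\ \int_0^{2W}g_{m/2}\big(u_R(x,y)\big)\sin\frac{\pi(x-X)}W\,\mathrm dx .
\end{equation}
If the integral vanishes for all $X$, we use $u$ in place of $g_{m/2}(u_R)$. Then $X(y)$ is almost surely defined. It is a function of $u(\cdot,y)$, and it is covariant under all translations in $x$. If (\ref{flat}) holds, then $g_{m/2}(u_R)=\frac m2\sq(\cdot-X_0)$ outside a set of measure $12R$. So $X$ is continuous on $I$ and
\begin{equation}\label{near}
\dist(X(y),X_0)\le CR\qquad\text{for }y\in I .
\end{equation}

\begin{proof}[Proof of Theorem \ref{THM1}]
From now on $y$ is time. Write $H=H_W^--\tau$ and $\mathcal Z(t)=\Tr e^{-tH}$. By Theorem \ref{THM2},
\begin{equation}\label{Zt}
\mathcal Z(t)=(1+o(1))\,nW\sqrt{\frac{2\tau}{\pi t}}\qquad\text{for }h\le t\le L .
\end{equation}
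By Proposition \ref{gap}, with the shorter side as the circle, $Z_{++}(W,L)\to2$. The factors $Z_0$ tend to $1$. This proves (iii).

\vskip1ex
\emph{Proof of (i).} Let $P=e^{-hH/2}$. Split it as $P=P_{\mathrm f}+B$, according to whether or not the field is flat on the slab $[0,h/2]$. Both operators have nonnegative symmetric kernels. By (\ref{HS}), Proposition \ref{short} and (\ref{Zt}),
\begin{equation}\label{B}
\|B\|^2\le\mathcal Z(h)\,e^{-ch}\le e^{-ch/2}.
\end{equation}
Under $\mu_{W,L}$, a given slab of thickness $h/2$ fails to be flat with probability at most $\|B\|\mathcal Z(L-h/2)/\mathcal Z(L)\le e^{-ch}$. A union bound and (\ref{near}) give (i).

\vskip1ex
\emph{Finite dimensional distributions.} The first sentence of (ii) follows from translation invariance in $x$. For $k\in\frac\pi W\ZZ$ let $F_k$ be the operator of multiplication by $e^{ikX}$. It is unitary, it shifts the momentum by $k$ with a suitable sign convention, and $F_kF_{k'}=F_{k+k'}$.

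By (\ref{near}), the kernel of $P_{\mathrm f}$ vanishes if the two values of $X$ are more than $CR$ apart. Comparing kernels and using (\ref{B}), we get
\[
\|F_kP-PF_k\|\le C|k|R+e^{-ch}.
\]
Let $\Pi_p$ be the projection on the $n$ lowest states of momentum $p$. For $|p|\le2L^{-1/3}$, Theorem \ref{THM2} shows that $P\Pi_p=\Pi_p+O(hL^{-2/3})$, and that $P$ has norm at most $e^{-ch}$ on the other states of momentum $p$. Hence
\begin{equation}\label{band}
\|(1-\Pi_{p+k})F_k\Pi_p\|\le Ch^9L^{-1/2}\qquad\text{for }|p|\le L^{-1/3},\ |k|\le2h^3L^{-1/2}.
\end{equation}

Fix $r$. Take heights $y_1<\dots<y_r$ in $[0,L)$ whose cyclic gaps $t_j=y_{j+1}-y_j$ are at least $L/(2h^{15})$. Take $|k_j|\le2h^3L^{-1/2}$ with $\sum k_j=0$, and put $q_j=k_1+\dots+k_j$. We have
\[
\EE\exp\Big(i\sum k_jX(y_j)\Big)=\mathcal Z(L)^{-1}\Tr\big(e^{-t_rH}F_{k_r}\cdots e^{-t_1H}F_{k_1}\big).
\]
By Theorem \ref{THM2} each factor $e^{-t_jH}$ can be replaced by $\sum_{|p|\le L^{-1/3}}e^{-t_j(\omega(p)-\tau)}\Pi_p$. The error in trace norm is smaller than any power of $W$. By (\ref{band}) the intermediate projections can be removed one by one, so that
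\[
\Tr\big(\Pi_pF_{k_r}\Pi_{p+q_{r-1}}\cdots\Pi_{p+q_1}F_{k_1}\big)=\Tr\big(\Pi_pF_{q_r}\big)+O(h^9L^{-1/2})=n+O(h^9L^{-1/2}).
\]
Moreover $\sum_p\prod_je^{-t_j(\omega(p+q_j)-\tau)}\le\sum_pe^{-L(\omega(p)-\tau)}$ by H\"older's inequality. In the relevant range $\omega(p)-\tau=p^2/2\tau+O(L^{-4/3})$. Since $L\le W^{2-a}$, Poisson summation turns the resulting Gaussian sums over $p$ into integrals, with a negligible error. We obtain
\begin{equation}\label{char}
\EE\exp\Big(i\sum k_jX(y_j)\Big)=\exp\Big(-\frac1{2\tau}\Big[\sum t_jq_j^2-\frac1L\Big(\sum t_jq_j\Big)^2\Big]\Big)+O(W^{-a/4}).
\end{equation}
The main term is the characteristic function of a Brownian bridge of length $L$ with variance $1/\tau$ per unit length.

\vskip1ex
\emph{Small scales.} We use Carne's inequality \cite{Ca85}. If $Q$ is a self-adjoint contraction and $\mathbf 1_AQ^i\mathbf 1_{A'}=0$ for all $i<d$, then $\|\mathbf 1_AQ^j\mathbf 1_{A'}\|\le2e^{-d^2/2j}$. We have $\|P_{\mathrm f}\|\le\|P\|\le1+e^{-cW}$, and $P_{\mathrm f}$ moves $X$ by at most $CR$. So
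\[
\|\mathbf 1_AP_{\mathrm f}^{\,j}\mathbf 1_{A'}\|\le Ce^{-ch^2}
\]
if $j\le L$ and the values of $X$ on $A$ and on $A'$ are at least $Rh\sqrt j$ apart. We insert this bound in the trace, let $A$ run through the events that $X$ lies in a given unit interval, and take a union bound over pairs of slabs. With probability tending to one,
\begin{equation}\label{mod}
\dist(X(y),X(y'))\le Ch^7\sqrt{1+|y-y'|}\qquad\text{for all }y,y' .
\end{equation}
The right side is $o(W)$. So the continuous lift of $X$ is periodic in $y$ and satisfies the same bound. Frequencies $\kappa/\sqrt L$ can therefore be rounded to $\frac\pi W\ZZ$ with a vanishing error. Now (\ref{char}) proves convergence of the finite dimensional distributions.

\vskip1ex
\emph{Tightness.} Choose $j_1$ with $h^{15}\le2^{j_1}<2h^{15}$. By (\ref{mod}) the oscillation of $X$ on intervals of length $2^{-j_1}L$ is at most $C\sqrt{L/h}=o(\sqrt L)$.

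For $1\le j\le j_1$ let $\Xi\in[-W,W]$ be an increment of $X$ over a length $2^{-j}L$, and put $b=2^{-j/8}\sqrt L$. If $|\Xi|\ge b$, the average of $(1-\cos k\Xi)^2$ over $k\in\frac\pi W\ZZ\cap[0,1/b]$ is at least a positive constant. By (\ref{char}),
\[
\EE(1-\cos k\Xi)^2\le Ck^4(2^{-j}L)^2+CW^{-a/4}.
\]
Hence $\mu_{W,L}(|\Xi|\ge b)\le C2^{-3j/2}+CW^{-a/4}$. We sum over the $2^j$ dyadic increments of each level $j_0\le j\le j_1$. Outside an event of probability $C2^{-j_0/2}+o(1)$, chaining then bounds the oscillation of $X/\sqrt L$ on intervals of length $2^{-j_0}L$ by $C2^{-j_0/8}+o(1)$. This proves tightness in $C[0,1]$ and completes the proof of (ii).
\end{proof}

\begin{thebibliography}{OWW14}
\small
\bibitem[BFG78]{BFG78} {\sc Bellissard, J.; Fr\"ohlich, J.; Gidas, B.} Soliton mass and surface tension in the $(\lambda|\phi|^4)_2$ quantum field model. {\em Comm. Math. Phys.} 60 (1978).

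\bibitem[BBB08]{BBB08} {\sc Bertini, L.; Brassesco, S.; Butt\`a, P.} Dobrushin states in the $\phi^4_1$ model. {\em Arch. Ration. Mech. Anal.} 190 (2008).

\bibitem[BBD24]{BBD24} {\sc Bertini, L.; Butt\`a, P.; Di Ges\`u, G.} Asymptotics of the $\phi^4_1$ measure in the sharp interface limit. arXiv:2407.02225.

\bibitem[BI92]{BI92} {\sc Borgs, C.; Imbrie, J. Z.} Finite-size scaling and surface tension from effective one dimensional systems. {\em Comm. Math. Phys.} 145 (1992).

\bibitem[BZ85]{BZ85} {\sc Br\'ezin, E.; Zinn-Justin, J.} Finite size effects in phase transitions. {\em Nuclear Phys. B} 257 (1985).

\bibitem[Ca85]{Ca85} {\sc Carne, T. K.} A transmutation formula for Markov chains. {\em Bull. Sci. Math.} 109 (1985).

\bibitem[dPD03]{dPD03} {\sc Da Prato, G.; Debussche, A.} Strong solutions to the stochastic quantization equations. {\em Ann. Probab.} 31 (2003).

\bibitem[DS85]{DS85} {\sc Dobrushin, R. L.; Shlosman, S. B.} Constructive criterion for the uniqueness of Gibbs field. In {\em Statistical Physics and Dynamical Systems}, Birkh\"auser, 1985.

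\bibitem[Er10]{Er10} {\sc Erbar, M.} Low noise limit for the invariant measure of a multi-dimensional stochastic Allen-Cahn equation. arXiv:1012.2718.

\bibitem[Fr76]{Fr76} {\sc Fr\"ohlich, J.} New super-selection sectors (``soliton-states'') in two dimensional Bose quantum field models. {\em Comm. Math. Phys.} 47 (1976).

\bibitem[FM87]{FM87} {\sc Fr\"ohlich, J.; Marchetti, P. A.} Soliton quantization in lattice field theories. {\em Comm. Math. Phys.} 112 (1987).

\bibitem[Ga72]{Ga72} {\sc Gallavotti, G.} The phase separation line in the two-dimensional Ising model. {\em Comm. Math. Phys.} 27 (1972).

\bibitem[GST24]{GST24} {\sc Gess, B.; Seong, K.; Tsatsoulis, P.} Low temperature expansion for the Euclidean $\Phi^4_2$-measure. {\em Preprint}, 2024.

\bibitem[GJ87]{GJ87} {\sc Glimm, J.; Jaffe, A.} {\em Quantum Physics: A Functional Integral Point of View.} Second edition, Springer, 1987.

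\bibitem[GJS76]{GJS76} {\sc Glimm, J.; Jaffe, A.; Spencer, T.} A convergent expansion about mean field theory I, II. {\em Ann. Physics} 101 (1976).

\bibitem[GI05]{GI05} {\sc Greenberg, L.; Ioffe, D.} On an invariance principle for phase separation lines. {\em Ann. Inst. H. Poincar\'e Probab. Statist.} 41 (2005).

\bibitem[GW09]{GW09} {\sc Gu, Z.-C.; Wen, X.-G.} Tensor-entanglement-filtering renormalization approach and symmetry-protected topological order. {\em Phys. Rev. B} 80 (2009).

\bibitem[GRS75]{GRS75} {\sc Guerra, F.; Rosen, L.; Simon, B.} The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics. {\em Ann. of Math.} 101 (1975).

\bibitem[GRS76]{GRS76} {\sc Guerra, F.; Rosen, L.; Simon, B.} Boundary conditions for the $P(\phi)_2$ Euclidean field theory. {\em Ann. Inst. H. Poincar\'e Sect. A} 25 (1976).

\bibitem[HW15]{HW15} {\sc Hairer, M.; Weber, H.} Large deviations for white-noise driven, nonlinear stochastic PDEs in two and three dimensions. {\em Ann. Fac. Sci. Toulouse Math.} 24 (2015).

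\bibitem[Hi79]{Hi79} {\sc Higuchi, Y.} On some limit theorems related to the phase separation line in the two-dimensional Ising model. {\em Z. Wahrsch. Verw. Gebiete} 50 (1979).

\bibitem[HK74]{HK74} {\sc H{\o}egh-Krohn, R.} Relativistic quantum statistical mechanics in two-dimensional space-time. {\em Comm. Math. Phys.} 38 (1974).

\bibitem[Lu86]{Lu86} {\sc L\"uscher, M.} Volume dependence of the energy spectrum in massive quantum field theories I. {\em Comm. Math. Phys.} 104 (1986).

\bibitem[Mu89]{Mu89} {\sc M\"unster, G.} Tunneling amplitude and surface tension in $\phi^4$-theory. {\em Nuclear Phys. B} 324 (1989).

\bibitem[OWW14]{OWW14} {\sc Otto, F.; Weber, H.; Westdickenberg, M. G.} Invariant measure of the stochastic Allen-Cahn equation: the regime of small noise and large system size. {\em Electron. J. Probab.} 19 (2014).

\bibitem[PF83]{PF83} {\sc Privman, V.; Fisher, M. E.} Finite-size effects at first-order transitions. {\em J. Statist. Phys.} 33 (1983).

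\bibitem[Si74]{Si74} {\sc Simon, B.} {\em The $P(\phi)_2$ Euclidean (Quantum) Field Theory.} Princeton University Press, 1974.

\bibitem[St20]{St20} {\sc Stuart, D. M. A.} Hamiltonian quantization of solitons in the $\phi^4_{1+1}$ quantum field theory. {\em Preprint}, 2020.

\bibitem[We10]{We10} {\sc Weber, H.} Sharp interface limit for invariant measures of a stochastic Allen-Cahn equation. {\em Comm. Pure Appl. Math.} 63 (2010); arXiv:0908.2717.
\end{thebibliography}
\end{document}
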